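\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bl}{\mathbf{l}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\vep}{\varepsilon}
\newcommand{\Sing}{\mathfrak{S}}
\newcommand{\Jint}{\mathfrak{J}}
\DeclareMathOperator{\Av}{Av}
\newcommand{\sect}[2]{\par\vspace{0.5cm}\textbf{#1. #2}\par\nopagebreak\vspace{0.3cm}}
\newcommand{\stm}[1]{\par\vspace{0.3cm}\textsc{#1}}

\begin{document}

\begin{center}
{\bfseries Quadratic forms in three prime variables\\ represent almost all admissible integers}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{0.3cm}

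{\small
\textbf{Abstract.} Let $Q$ be an arbitrary integral quadratic form of rank at least three. We prove that the Hardy--Littlewood formula for the number of solutions of
\[
Q(p_1,\ldots,p_d)=n
\]
in primes holds in mean square over $n$, with a saving of any power of the logarithm. This extends Hua's theorem on three squares of primes to all such forms, and the condition on the rank cannot be relaxed. We deduce an asymptotic formula, valid for every $n$, for the equation $Q_1(p_1,p_2,p_3)+Q_2(p_4,p_5)=n$ with any nondegenerate $Q_1,Q_2$. We also show that, for every $1<\theta<2$, the number $p_1p_2+p_1p_3+p_2p_3$ has a prime factor exceeding $X^{\theta}$ for a proportion $\ln(2/\theta)+o(1)$ of the triples of primes in $(X,2X]$. A positive proportion was known for $\theta<1.188\ldots$.

\vspace{0.2cm}

Bibliography: 28 titles.
}

\sect{1}{Introduction.}

Let $Q$ be a quadratic form in $d$ variables with integer coefficients, and consider the equation
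\begin{equation}\label{eq}
Q(p_1,\ldots,p_d)=n
\end{equation}
in prime numbers. We call $n$ \emph{admissible} if $Q(x)=n$ is solvable in $p$-adic units for every prime $p$. In 1938, L.-K.~Hua \cite{Hua} proved that every large admissible $n$ is a sum of five squares of primes, and that almost every admissible $n$ is a sum of three. W.~Schwarz \cite{Sch} bounded the number of exceptions $n\le N$ in the second result by $O(N(\ln N)^{-A})$; see \cite{HK} for sharper bounds and \cite{G4} for four squares.

These results depend on the form being diagonal. Non-diagonal equations (\ref{eq}) were treated by J.~Liu \cite{Liu} in ten variables, by L.~Zhao \cite{Zhao} in nine, and by B.~Green \cite{G8}, J.~Dobrowolski \cite{Dob} and A.~Kowalska \cite{Kow} in eight. The recent preprint \cite{Seven} is devoted to seven variables. The mean square problem for a ternary form leads to the equation $Q(x)=Q(y)$ in six primes, which lies below this range.

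The best known non-diagonal example is
\begin{equation}\label{FS}
p_1p_2+p_1p_3+p_2p_3,\qquad X<p_1,p_2,p_3\le 2X.
\end{equation}
By means of Kloosterman sums over primes, \'E.~Fouvry and I.E.~Shparlinski \cite{FS} found numbers (\ref{FS}) with a prime factor exceeding $X^{\theta}$, $\theta=1.10028$. R.C.~Baker \cite{Bak} raised the exponent to $1.1673$, and A.J.~Irving \cite{Irv} obtained a positive proportion of the triples for each $\theta<1.188\ldots$.

In this paper we prove the analogue of Hua's three squares theorem for every form of rank at least three. Theorem 6.1 gives the Hardy--Littlewood formula in mean square. It also allows the coordinates to be replaced by any number of pairwise non-parallel affine forms. Theorem 7.1 shows that, if $Q$ takes a positive value at a point with positive coordinates, then (\ref{eq}) is solvable for all but $O(N(\ln N)^{-A})$ admissible $n\le N$. In Theorem 8.1 we pass to individual $n$ for forms in five or more variables which split into parts of ranks at least three and two. Theorem 8.2 settles the problem on the numbers (\ref{FS}) in the whole range $\theta<2$.

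The difficulty is in the minor arcs. For $d=3$ their mean square has to be $o(X^4)$, whereas the usual bilinear estimate gives only about $X^5$. We avoid them by writing $Q(x)=Q(y)$ as the Pl\"ucker relation, whose integer solutions come from products $u\wedge v$ with $u,v\in\Z^4$. For fixed $u$, all the prime variables are linear functions of $v$. This makes it possible to bound the mean square by a Gowers norm (Theorem 3.2), and then to replace the von Mangoldt function by a short sum of Ramanujan sums.

The use of Cauchy's inequality along linear forms follows B.~Green and T.~Tao \cite{GT}. Lemma 2.3 is a case of the concatenation principle of T.~Tao and T.~Ziegler \cite{TZ}, made quantitative by S.~Peluse and S.~Prendiville \cite{PP}; our proof follows the idea of N.~Kravitz, B.~Kuca and J.~Leng \cite{KKL}. The deep input on primes is the theorem of Leng \cite{Leng}, which rests on \cite{LSS}. Concatenation was combined with that theorem for binary forms by B.~Green and M.~Sawhney \cite{GS}; see also \cite{AW}. The constants in our results on primes are ineffective.

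\stm{Notations.} The letters $\Lambda,\mu,\varphi,\tau,\sigma$ denote the usual arithmetic functions, $e(\alpha)=e^{2\pi i\alpha}$, and $\sum'$ runs over a reduced residue system. The parameter $X$ is large and $\LL=\ln X$. Implied constants may depend on the forms and on all fixed exponents. We write $U\lesssim V$, or $V\gtrsim U$, if $|U|\le \LL^{C}V$ for a constant $C$. In a statement of the type ``$U\gtrsim1$ implies $V\gtrsim1$'', the exponent in the conclusion depends only on the forms and on the exponents in the hypotheses. A function $f$ on $\Z$ is \emph{tame} if $f\lesssim1$ and $f$ is supported in $|x|\lesssim X$.

The symbol $\E$ denotes expectation. The following facts are used without comment. If $0\le\xi\lesssim1$ and $\E\xi\gtrsim1$, then $\xi\gtrsim1$ with probability $\gtrsim1$, and $\E\xi^{c}\gtrsim1$ for any fixed $c>0$. Moreover, the bound $\E\xi\gtrsim 1$ survives the removal of an event of probability $\LL^{-C}$, if $C$ is large enough.

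\sect{2}{Box norms along arithmetic progressions.}

For a finitely supported function $f$ on $\Z$, put $\Delta_kf(x)=f(x)\overline{f(x+k)}$ and $\Delta_{\bk}=\Delta_{k_1}\cdots\Delta_{k_s}$. For a vector $\ba=(a_1,\ldots,a_s)$ of positive integers, we use the normalized summation
\[
\M^{\ba}_{\bk}=\frac{a_1\cdots a_s}{X^{s}}\sum_{k_1\in a_1\Z}\cdots\sum_{k_s\in a_s\Z}.
\]
If all $a_j\lesssim X$, the vectors with $|\bk|\lesssim X$ have total weight $\lesssim1$, so this summation behaves like an expectation. For $s=0$, both $\Delta_{\bk}$ and $\M^{\ba}_{\bk}$ are the identity. Let $\CC$ be complex conjugation. For $s\ge1$ put
\[
\langle (f_{\vep})\rangle_{\ba}=\M^{\ba}_{\bk}\,\frac1X\sum_{x}\prod_{\vep\in\{0,1\}^s}\CC^{|\vep|}f_{\vep}(x+\vep\cdot\bk),
\qquad
[f]_{\ba}=\M^{\ba}_{\bk}\,\frac1X\sum_x\Delta_{\bk}f(x).
\]
The sum over $x$ and $k_s$ in $[f]_{\ba}$ is a sum of squared moduli, one for each residue class modulo $a_s$. Hence $[f]_{\ba}\ge0$. Cauchy's inequality, applied in this way to each direction in turn, gives the Gowers--Cauchy--Schwarz inequality
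\begin{equation}\label{GCS}
|\langle (f_{\vep})\rangle_{\ba}|^{2^s}\le\prod_{\vep}[f_{\vep}]_{\ba}.
\end{equation}
The order of the $a_j$ is immaterial, and
\begin{equation}\label{rec}
[f]_{(\ba,\bb)}=\M^{\ba}_{\bk}[\Delta_{\bk}f]_{\bb}.
\end{equation}

Let $1^s$ be the vector of $s$ ones, and put $U_s(f)=[f]_{1^s}$. For $s\ge2$, the quantity $U_s(f)^{1/2^s}$ is the Gowers norm. It obeys the triangle inequality and does not change when $f$ is multiplied by $e(\alpha x)$. It also does not change when $f$ is transplanted to a progression by a map $x\mapsto mx+c$, $m\ne0$, and extended by zero.

\stm{Lemma 2.1.} \emph{Let $s\ge2$ and let $f$ be tame. Then $U_s(f1_I)\lesssim U_s(f)$ for any interval $I$. If $m\ge 1$ is an integer and $f_m(x)=f(mx)$, then $U_s(f_m)\le U_s(f)$.}

\stm{Proof.} We may suppose that $I$ has length $\lesssim X$. The Fourier transform of $1_I$ then has $L^1$-norm $O(\LL)$, and the triangle inequality gives the first bound. For the second, note that $U_s(f_m)=U_s(f1_{m\Z})$ and that $1_{m\Z}$ is an average of additive characters. $\Box$

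\stm{Lemma 2.2.} \emph{Let $\phi$ be tame. Suppose that $a,b_1,\ldots,b_s\lesssim\sqrt X$ and $(a,b_j)\lesssim1$ for all $j$. Put $g(x)=\M^{a}_{h}\phi(x+h)$. Then, for any interval $I$ of length $\lesssim X$,}
\[
[g1_I]_{\bb}^{\,2}\lesssim U_{s+1}(\phi)+X^{-1/2}.
\]

\stm{Proof.} The function $g$ has period $a$, and $g\lesssim1$. Put
\[
c(\bl)=\frac1a\sum_{x\bmod a}\Delta_{\bl}g(x),\qquad V=\frac1{a^s}\sum_{\bl\bmod a}|c(\bl)|^2 .
\]
For fixed $\bl$, the variable $x$ in $[g1_I]_{\bb}$ runs over an interval, which is empty unless $|\bl|\lesssim X$. The sum over $x$ is $\lesssim X|c(\bl)|+\sqrt X$. Each class modulo $a$ contains $\lesssim X/(ab_j)$ multiples $l_j$ of $b_j$ with $|l_j|\lesssim X$. Therefore
\[
[g1_I]_{\bb}\lesssim\frac1{a^s}\sum_{\bl\bmod a}|c(\bl)|+X^{-1/2}\le V^{1/2}+X^{-1/2}.
\]
The sum defining $U_{s+1}(g1_{[1,X]})$ runs over the integer points of a polytope. Cutting it into cubes of side $a$, we get
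\[
U_{s+1}(g1_{[1,X]})-c_sV\lesssim X^{-1/2},
\]
where $c_s>0$ depends only on $s$. On the other hand, $g1_{[1,X]}$ is a combination of the functions $\phi(\cdot+h)1_{[1,X]}$ with total weight $\lesssim1$. By Lemma 2.1, $U_{s+1}(g1_{[1,X]})\lesssim U_{s+1}(\phi)$. $\Box$

\stm{Lemma 2.3.} \emph{Let $s,r\ge0$, $s+r\ge1$ and $\kappa=r+s(s+3)/2$. Let $\ba$ be a random vector of $s$ positive integers such that $a_j\lesssim\sqrt X$, and each $a_j$ takes any given value with probability $\lesssim X^{-1/2}$. If $f$ is tame and $\E[f]_{(\ba,1^r)}\gtrsim1$, then $U_{\kappa}(f)\gtrsim1$.}

\stm{Proof.} We use induction on $s$, the case $s=0$ being trivial. Let $s\ge1$. It is enough to treat $r=0$. Indeed, by (\ref{rec}) there are $\gtrsim X^r$ vectors $\bl\in\Z^r$ with $\E[\Delta_{\bl}f]_{\ba}\gtrsim1$. We may apply the case $r=0$ to each $\Delta_{\bl}f$ and use (\ref{rec}) again.

Let $J$ be an interval of length $\lesssim X$ containing the support of $f$. Define the tame function $D_{\ba}$ by
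\[
\overline{D_{\ba}(x)}=1_J(x)\,\M^{\ba}_{\bk}\prod_{\vep\ne0}\CC^{|\vep|}f(x+\vep\cdot\bk).
\]
Then $[f]_{\ba}=X^{-1}\sum_x f(x)\overline{D_{\ba}(x)}$. If $\bb$ is an independent copy of $\ba$, Cauchy's inequality in $x$ gives
\[
\E\,\frac1X\sum_xD_{\bb}(x)\overline{D_{\ba}(x)}\gtrsim1 .
\]
The expression under the expectation is $\langle(f_{\vep})\rangle_{\ba}$, where $f_0=D_{\bb}$ and all the other $f_{\vep}$ equal $f$.

Write $\ba=(\ba',a)$. If $s\ge2$, fix the last shift $h\in a\Z$ and apply (\ref{GCS}) in the directions $\ba'$. This yields
$\E\,\M^a_h\,[D_{\bb}\overline{f(\cdot+h)}]_{\ba'}\gtrsim1$.
Expanding and summing over $h$ first, we obtain
\begin{equation}\label{dual}
\E\,\M^{\ba'}_{\bk}\,|T|\gtrsim1,\qquad
T=\frac1X\sum_xg(x)\overline{\Delta_{\bk}D_{\bb}(x)},\qquad
g(x)=\M^a_h\Delta_{\bk}f(x+h).
\end{equation}
For $s=1$, the bound (\ref{dual}) is immediate.

Fix $\ba,\bb,\bk$. Let $\eta$ run over $\{0,1\}^{s-1}$, and put $I=\bigcap_{\eta}(J-\eta\cdot\bk)$. Then
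\[
\overline{\Delta_{\bk}D_{\bb}(x)}=1_I(x)\Bigl(\prod_{\eta}\M^{\bb}_{\bl_{\eta}}\Bigr)\prod_{\vep\ne0}\prod_{\eta}\CC^{|\vep|+|\eta|}f(x+\eta\cdot\bk+\vep\cdot\bl_{\eta}).
\]
Substitute $\bl_{\eta}=\bl+\bm_{\eta}$ with $\bm_0=0$. Only vectors with $|\bm_{\eta}|\lesssim X$ contribute, and their total weight is $\lesssim1$. When they are fixed, the sum over $x$ and $\bl$ in $T$ is $\langle(f_{\vep})\rangle_{\bb}$, where now
\[
f_0=g1_I,\qquad f_{\vep}(y)=\prod_{\eta}\CC^{|\eta|}f(y+\eta\cdot\bk+\vep\cdot\bm_{\eta})\quad(\vep\ne0).
\]
These functions are tame, so (\ref{GCS}) gives $|T|^{2^s}\lesssim[g1_I]_{\bb}$.

The probability that $(a,b_j)>K$ is $\lesssim\sum_{m>K}m^{-2}\ll K^{-1}$. Hence we may restrict (\ref{dual}) to the event that all $(a,b_j)\lesssim1$. Lemma 2.2 with $\phi=\Delta_{\bk}f$ now gives
\[
\E[f]_{(\ba',1^{s+1})}=\E\,\M^{\ba'}_{\bk}U_{s+1}(\Delta_{\bk}f)\gtrsim1,
\]
and the induction hypothesis applies. $\Box$

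\sect{3}{Estimates of sums over the Pl\"ucker cone.}

We identify $\bigwedge^2\Z^4$ with $\Z^6$, and denote by $\mathcal K$ the set of integer solutions of
\begin{equation}\label{Pl}
z_{12}z_{34}+z_{13}z_{42}+z_{14}z_{23}=0 .
\end{equation}
An oriented lattice $\Gamma\subset\Z^4$ of rank two with positive basis $u,v$ defines the point $z_{\Gamma}=u\wedge v$ of $\mathcal K$, and $|z_{\Gamma}|=\det\Gamma$. Every primitive $z\in\mathcal K$ comes from exactly one oriented lattice. The point $nz$, $n\ge1$, comes from its $\sigma(n)$ sublattices of index $n$.

A pair $u,v$ is called \emph{reduced} if
\begin{equation}\label{red}
0<|u|\le|v|,\qquad 2|u\cdot v|\le|u|^2 .
\end{equation}
In this case $|u||v|\le2|u\wedge v|$. Every $\Gamma$ has at least one and at most $O(1)$ positive reduced bases. If one of them satisfies (\ref{red}) with strict inequalities, there are exactly two.

A linear form $\omega$ on $\Z^6$ is called \emph{nondegenerate} if the alternating form $\omega(u\wedge v)$ is nondegenerate. We need three counting lemmas, the first two of which are classical.

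\stm{Lemma 3.1.} \emph{A fixed rational quadratic form of rank at least three in $m$ variables has $O(Z^{m-2}\ln Z)$ integer zeros of length at most $Z$, where $Z\ge2$.}

\stm{Proof.} We may suppose that the form is diagonal and integral. If its rank is at least four, use H\"older's inequality and the bound $\int_0^1|\sum_{|x|\le Z}e(\alpha x^2)|^4d\alpha\ll Z^2\ln Z$. If the rank is three, use the fact that a nonsingular conic has $O(Z)$ rational points of height at most $Z$. $\Box$

\stm{Lemma 3.2.} \emph{There are $O(Z^3P^2)$ reduced pairs with $|u|\le P$ and $|u\wedge v|\le Z$. In particular} (cf.\ \cite{Schm}), \emph{there are $O(Z^4)$ lattices with $\det\Gamma\le Z$.}

\stm{Proof.} Fix $u$, and suppose that its first coordinate is the largest in modulus. The last three coordinates of $v$ take $O(Z^3|u|^{-3})$ values. By (\ref{red}), the first one then takes $O(|u|)$ values. It remains to sum over $u$. For the second assertion take $P=\sqrt{2Z}$. $\Box$

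\stm{Lemma 3.3.} \emph{Let $\omega_0,\omega$ be linearly independent integral linear forms on $\Z^6$, and let $Z\ge2$. Consider the pairs $u,h\in\Z^4$ with $0<|u|\le Z$ and $|h|\le Z$. At most $O(Z^6\ln^2Z)$ of them satisfy $\omega_0(u\wedge h)=0$. If $\omega$ is nondegenerate, at most $O(Z^4\ln^2Z)$ of them satisfy $\omega_0(u\wedge h)=\omega(u\wedge h)=0$.}

\stm{Proof.} The conditions place $u\wedge h$ in a subspace $V$ of dimension $m=5$ or $m=4$. Restriction to a hyperplane lowers the rank of a quadratic form by at most two. If $\omega$ is nondegenerate, its Pfaffian is nonzero, which means that the form (\ref{Pl}) has rank five on $\ker\omega$. Thus in both cases (\ref{Pl}) has rank at least three on $V$.

The pairs with $u\wedge h=0$ number $\ll\sum_{0<|u_0|\le Z}(Z/|u_0|)^2\ll Z^4$. Every other pair is a basis of a lattice $\Gamma$ with successive minima $\lambda_1\le\lambda_2\le Z$.

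Such a lattice has $O(Z^2/\det\Gamma)$ bases in the ball of radius $Z$. Indeed, each $u$ is completed by $O(Z/|u|)$ vectors $h$. The primitive vectors with $|u|<\lambda_2$, of which there are at most two, contribute $O(Z/\lambda_1)=O(Z^2/\det\Gamma)$. For $T\ge\lambda_2$, there are $O(T^2/\det\Gamma)$ vectors with $T\le|u|<2T$, and they contribute $O(ZT/\det\Gamma)$.

Writing $z_{\Gamma}=nz$ with $z$ primitive, we bound the number of the remaining pairs by a constant times
\[
\sum_{z}\ \sum_{n\le Z^2/|z|}\sigma(n)\frac{Z^2}{n|z|}\ll Z^4\sum_{\substack{z\in V\cap\mathcal K\\0<|z|\le Z^2}}\frac1{|z|^{2}}\ll Z^{2m-4}\ln^2Z,
\]
where the last step uses Lemma 3.1. $\Box$

\stm{Theorem 3.1.} \emph{Let $\omega_0,\ldots,\omega_s$, $s\ge1$, be nonzero integral linear forms on $\Z^6$, and suppose that none of $\omega_1,\ldots,\omega_s$ is proportional to $\omega_0$. There is $\kappa\ge2$, depending only on the forms, with the following property. Let $f$ be tame, let $b_1,\ldots,b_s\lesssim1$ be functions on $\Z$, and suppose that}
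\[
\Phi(z)=f(\omega_0(z))\prod_{j=1}^sb_j(\omega_j(z))
\]
\emph{is supported in $|z|\ll X$. If $\bigl|\sum_{z\in\mathcal K}\Phi(z)\bigr|\gtrsim X^4$, then $U_{\kappa}(f)\gtrsim1$.}

\stm{Proof.} Put $Y=\sqrt X$.

\textsc{Passage to reduced pairs.} Since $\sum_{m|n}\mu(m)m\,\sigma(n/m)=1$, we have
\[
\sum_{z\in\mathcal K,\ z\ne0}\Phi(z)=\sum_{m\ge1}\mu(m)m\sum_{\Gamma}\Phi(mz_{\Gamma}).
\]
By Lemma 3.2, the terms with $m>K$ contribute $\lesssim X^4K^{-2}$. Hence $|\sum_{\Gamma}\Phi(mz_{\Gamma})|\gtrsim X^4$ for some $m\lesssim1$. Replacing $f(x)$ and $b_j(x)$ by $f(mx)$ and $b_j(mx)$, and using Lemma 2.1, we may suppose that $m=1$.

Let $\delta=\LL^{-C}$ with $C$ large. By Lemma 3.2, only $O(\delta^2X^4)$ reduced pairs with $|u\wedge v|\ll X$ have $|u|\le\delta Y$. For the others, $|u|\ll Y$ and $|v|\le Y_1$, where $Y_1\asymp Y/\delta$. Among these, $\lesssim Y^7$ pairs give equality in (\ref{red}). Consequently,
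\begin{equation}\label{uv}
\sum_{\delta Y<|u|\ll Y}\Bigl|\sum_{v\in\mathcal D_u}\Phi(u\wedge v)\Bigr|\gtrsim Y^8,
\end{equation}
where $\mathcal D_u$ is the set of $v$ satisfying (\ref{red}) and $|v|\le Y_1$.

Each inner sum is $\lesssim Y^4$. For $1\le H\le Y$, translating $\mathcal D_u$ by an integer vector of length at most $sH$ changes the inner sum by $\lesssim HY^3$. We fix $H\gtrsim Y$ so small that such changes do not affect (\ref{uv}).

\textsc{The choice of shifts.} Let $j\ge1$ and suppose that $\omega_j$ is degenerate. Its radical is a plane. This plane is not contained in the radical of $\omega_0$, since the two forms are not proportional. Thus there is $e_j\in\Z^4$ such that $\omega_j(u\wedge e_j)$ vanishes identically in $u$, while $\omega_0(u\wedge e_j)$ does not. Put
\[
\mathcal H_j=\{te_j:\ 1\le t\le H/|e_j|\},\qquad a_j(u)=|\omega_0(u\wedge e_j)| .
\]
If $\omega_j$ is nondegenerate, put
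\[
\mathcal H_j=\{h\in\Z^4:\ |h|\le H,\ \omega_j(u\wedge h)=0\},\qquad a_j(u)=1 .
\]
In this case $\omega_j(u\wedge h)$ takes $O(HY)$ values on the $\gg H^4$ points with $|h|\le H/2$. Taking differences inside the largest fibre, we find that $|\mathcal H_j|\gg H^3/Y\gtrsim X$.

We call $u$ \emph{good} if it has the following three properties.

(i) The equation $\omega_0(u\wedge h)=0$ has $\lesssim Y^2$ solutions with $|h|\le2Y_1$.

(ii) For each nondegenerate $\omega_j$, $j\ge1$, the system $\omega_0(u\wedge h)=\omega_j(u\wedge h)=0$ has $\lesssim1$ solutions with $|h|\le2Y_1$.

(iii) For each degenerate $\omega_j$, $j\ge1$, we have $a_j(u)\gtrsim Y$.

For any prescribed $C'$, the exponents here can be chosen so that all but $Y^4\LL^{-C'}$ vectors $u$ are good. For (i) and (ii) this follows from Lemma 3.3, and for (iii) it is clear. So we may restrict (\ref{uv}) to good $u$, and there are $\gtrsim Y^4$ of them.

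Fix a good $u$. Choose $h_j,h_j'\in\mathcal H_j$ uniformly and independently, and put $k_j=\omega_0(u\wedge(h_j'-h_j))$. The $k_j$ are independent, and $k_j\in a_j(u)\Z$. By (ii) and (iii),
\begin{equation}\label{prob}
\text{each value of }k_j\text{ has probability }\lesssim a_j(u)/X .
\end{equation}

\textsc{Elimination of the functions} $b_j$. By the choice of $H$,
\begin{equation}\label{shift}
\sum_{u\text{ good}}\ \sum_{|v|\le Y_1}\bigl|\E\,\Phi\bigl(u\wedge(v+h_1+\cdots+h_s)\bigr)\bigr|\gtrsim Y^8 .
\end{equation}
The factor of $\Phi$ containing $b_j$ does not depend on $h_j$. We apply Cauchy's inequality $s$ times, doubling $h_j$ and removing $b_j$ at the $j$th step. The $2^s$th power of a term of (\ref{shift}) is then seen to be $\lesssim B_u(\omega_0(u\wedge v))$, where
\[
B_u(x)=\E\,\Delta_{\bk}f\Bigl(x+\sum_{j=1}^s\omega_0(u\wedge h_j)\Bigr)\ge0 .
\]
By (i), each integer is a value of $\omega_0(u\wedge v)$ for $\lesssim Y^2$ vectors $v$. Using (\ref{prob}) and Cauchy's inequality, we get
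\[
\sum_{|v|\le Y_1}B_u(\omega_0(u\wedge v))\lesssim Y^2\,\E\sum_x\Delta_{\bk}f(x)
\lesssim Y^2\,\M^{\ba(u)}_{\bk}\Bigl|\sum_x\Delta_{\bk}f(x)\Bigr|
\lesssim Y^4\,[f]_{(\ba(u),1)}^{1/2}.
\]
Thus the mean of $[f]_{(\ba(u),1)}$ over good $u$ is $\gtrsim1$. For degenerate $\omega_j$ we have $a_j(u)\ll Y$, and each value is attained by $O(Y^3)$ vectors $u$. The other $a_j(u)$ are equal to $1$. Lemma 2.3 completes the proof. $\Box$

\vspace{0.3cm}

From now on, $Q$ is a fixed integral quadratic form in $d$ variables, of rank at least three.

\stm{Theorem 3.2.} \emph{Let $\ell_0,\ldots,\ell_s$ be nonzero integral linear forms on $\Z^d$, and suppose that none of $\ell_1,\ldots,\ell_s$ is proportional to $\ell_0$. There is $\kappa\ge2$ with the following property. Let $f$ be tame, let $b_j\lesssim1$, and suppose that $F(x)=f(\ell_0(x))\prod_{j\ge1}b_j(\ell_j(x))$ is supported in $[-X,X]^d$. If}
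\[
\sum_n\Bigl|\sum_{Q(x)=n}F(x)\Bigr|^2\gtrsim X^{2d-2},
\]
\emph{then $U_{\kappa}(f)\gtrsim1$.}

\stm{Proof.} Choose an integer $d\times3$ matrix $T$ such that $Q(Tx)$ is nondegenerate, all three coefficients of $\ell_0(Tx)$ are nonzero, and each $\ell_j(Tx)$, $j\ge1$, is linearly independent of $\ell_0(Tx)$. Each requirement defines a nonempty Zariski open set, so such a matrix exists.

Only $O(X^{d-3})$ cosets $x_0+T\Z^3$ meet $[-X,X]^d$. By the triangle inequality, for one of them, with $x_0\in[-X,X]^d$, we have
\begin{equation}\label{slice}
\sum_{\substack{x,y\in\Z^3\\Q(x_0+Tx)=Q(x_0+Ty)}}F(x_0+Tx)\overline{F(x_0+Ty)}\gtrsim X^4 .
\end{equation}
Write $Q(x_0+Tx)=\frac12x\cdot Mx+c\cdot x+Q(x_0)$. Here $M$ is a fixed symmetric integer matrix with $D=\det M\ne0$, and $c\in\Z^3$, $|c|\ll X$. The equation in (\ref{slice}) is equivalent to
\[
w\cdot w'=0,\qquad w=x-y,\qquad w'=M(x+y)+2c .
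\]
This is (\ref{Pl}) for the point $z$ defined by $(z_{12},z_{13},z_{14})=w$ and $(z_{34},z_{42},z_{23})=w'$.

Let $M^*$ be the adjugate of $M$. The coordinates of $\xi=M^*w'+Dw$ and $\xi'=M^*w'-Dw$ are six independent integral linear forms in $z$, and
\[
\xi=2Dx+2M^*c,\qquad \xi'=2Dy+2M^*c .
\]
Hence a point $z\in\mathcal K$ comes from an integer pair $x,y$ exactly when each coordinate of $\xi$ and $\xi'$ lies in a prescribed class modulo $2D$.

It follows that (\ref{slice}) is a sum of the type considered in Theorem 3.1, with $\omega_0=\ell_0(T\xi)$. The other forms are $\ell_j(T\xi)$ for $j\ge1$, $\ell_j(T\xi')$ for $j\ge0$, and the coordinates of $\xi$ and $\xi'$. They do not depend on $x_0$, and none is proportional to $\omega_0$. The function attached to $\omega_0$ is $f$ transplanted to a progression with difference $2D$. It is tame and has the same Gowers norms as $f$. $\Box$

\sect{4}{Replacement of the von Mangoldt function by Ramanujan sums.}

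Let $\psi_1,\ldots,\psi_t$ be fixed nonconstant affine forms on $\Z^d$ with integer coefficients, whose linear parts are pairwise non-proportional. Let $\BB\subset[-X,X]^d$ be a product of intervals on which all the $\psi_i$ are positive. All estimates below are uniform in $\BB$. Put
\[
r(n)=\sum_{\substack{x\in\BB\cap\Z^d\\Q(x)=n}}\ \prod_{i=1}^t\Lambda(\psi_i(x)),\qquad S(\alpha)=\sum_nr(n)e(\alpha n).
\]
We use the approximation of D.R.~Heath-Brown \cite{HB}:
\[
\Lambda_R=\sum_{m\le R}g_m,\qquad g_m(n)=\frac{\mu(m)}{\varphi(m)}\sideset{}{'}\sum_{a\bmod m}e\Bigl(\frac{an}{m}\Bigr).
\]
Let $S_R$ be the sum obtained from $S$ on replacing $\Lambda$ by $\Lambda_R$.

For squarefree $m$ we have $g_m=\prod_{p|m}g_p$, where $g_p(n)=-1$ if $p\mid n$ and $g_p(n)=1/(p-1)$ otherwise. Denote by $\Av$ the mean value of a periodic function, and put
\[
\lambda_q(n)=\sum_{m|q}g_m(n)=\frac{q}{\varphi(q)}1_{(n,q)=1},\qquad \beta_p=\Av\prod_{i=1}^t\lambda_p(\psi_i).
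\]

\stm{Lemma 4.1.} \emph{We have $\beta_p=1+O(p^{-2})$. If $W$ has period $q$ in each variable and $|W|\le1$, then}
\[
\sum_{m_1,\ldots,m_t}\Av\Bigl(W\prod_ig_{m_i}(\psi_i)\Bigr)=\Av\Bigl(W\prod_i\lambda_q(\psi_i)\Bigr)\prod_{p\nmid q}\beta_p .
\]
\emph{The moduli of the terms with $\max m_i>R$ have sum $O(qR^{-1/2})$.}

\stm{Proof.} By the Chinese remainder theorem, each term is a product. One factor comes from the primes dividing $q$. Each prime $p\nmid q$ gives the factor $\Av\prod_{i\in I}g_p(\psi_i)$, where $I=\{i:p\mid m_i\}$. All the factors have modulus at most $1$.

For large $p$, the values of any two of the forms are independent and uniformly distributed modulo $p$. Since $\Av g_p=0$ and $\Av|g_p|=2/p$, the factor at such $p$ vanishes if $|I|=1$, and has modulus at most $4p^{-2}$ if $|I|\ge2$. The sum of these factors over all $I$ is $\beta_p$.

Multiply each term with $\max m_i>R$ by $([m_1,\ldots,m_t]/R)^{1/2}\ge1$. The sum of their moduli is then seen to be
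\[
\ll R^{-1/2}\prod_{p|q}(1+2^tp^{1/2})\prod_p(1+2^{t+2}p^{-3/2})\ll qR^{-1/2}.
\]
The series converges absolutely, and the identity follows. $\Box$

\stm{Lemma 4.2.} \emph{Let $N\asymp X$, $w=\exp((\ln N)^{1/10})$ and $\nu=\prod_{p\le w}\lambda_p$. For any fixed $\kappa\ge2$ and $B>0$,}
\[
U_{\kappa}\bigl((\Lambda-\nu)1_{[1,N]}\bigr)\ll\LL^{-B}.
\]

This combines two known results. Leng \cite[Th.~6]{Leng} (see also \cite[Prop.~4.6]{MTW}) obtains the bound $O(\exp(-\LL^{c}))$, $c>0$, when $\nu$ is corrected by the term coming from a possible exceptional zero. By Tao and Ter\"av\"ainen \cite[Th.~2.5]{TT}, the Gowers norm of this correction is $O(\tilde q^{-c})$, where $\tilde q$ is the exceptional modulus. Siegel's theorem shows that $\tilde q$ exceeds any fixed power of $\LL$.

A comparison of $\nu$ with $\Lambda_R$ is given in \cite{KMTT}. We include a proof of the case needed here.

\stm{Lemma 4.3.} \emph{Let $N\asymp X$ and $R=\LL^C$, where $C>0$ is fixed. For any fixed $\kappa\ge2$,}
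\[
U_{\kappa}\bigl((\Lambda-\Lambda_R)1_{[1,N]}\bigr)\ll R^{-1/2}.
\]

\stm{Proof.} By Lemma 4.2 we may replace $\Lambda$ by $\nu$. We have to sum
\[
\Pi(x,\bk)=\prod_{\vep\in\{0,1\}^{\kappa}}(\nu-\Lambda_R)(x+\vep\cdot\bk)
\]
over a polytope of volume $\mathcal V\asymp X^{\kappa+1}$. Expand $\Pi$ into $\lesssim1$ products, each factor of which is $\nu$ or some $g_m$ with $m\le R$. In one such product, fix $(x,\bk)$ modulo the product of these $m$, which is $\lesssim1$.

What remains is a sieve problem of dimension at most $2^{\kappa}$, with primes up to $w$. Counting lattice points in residue classes gives it a level of distribution $X^c$, where $c=c(\kappa)>0$. By the fundamental lemma \cite[Lemma 6.3]{IK}, the sum of each product equals $\mathcal V$ times its mean value, with an error $O(X^{\kappa+1}e^{-\sqrt{\LL}})$. Therefore
\[
U_{\kappa}\bigl((\nu-\Lambda_R)1_{[1,N]}\bigr)\ll|\Av\Pi|+e^{-\sqrt{\LL}/2}.
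\]
As $R\le w$, the difference $\nu-\Lambda_R$ is a sum of distinct $g_m$ with $m>R$. Lemma 4.1, applied to the forms $x+\vep\cdot\bk$ with $q=1$, gives $\Av\Pi\ll R^{-1/2}$. $\Box$

\stm{Lemma 4.4.} \emph{With $N,R,\kappa$ as in Lemma} 4.3, \emph{we can write $\Lambda_R=\Lambda'+\Lambda''$, where $|\Lambda'|\le\LL$, $|\Lambda''|\le R$, and $U_{\kappa}(\Lambda''1_{[1,N]})\ll\LL^{-B}$ for every fixed $B$.}

\stm{Proof.} Let $\Lambda''$ be the restriction of $\Lambda_R$ to the set where $|\Lambda_R|>\LL$. Since $|g_m(n)|\le1/\varphi(m/(m,n))$, we have $\Lambda_R(n)\ll\tau_R(n)\ln R$, where $\tau_R(n)$ counts the divisors of $n$ up to $R$. For each fixed $k$,
\[
\sum_{n\le N}\tau_R(n)^k\le N\sum_{m_1,\ldots,m_k\le R}\frac1{[m_1,\ldots,m_k]}\ll N(\ln R)^{2^k}.
\]
Now $\ln R\ll\ln\LL$. Hence $\Lambda''$ is nonzero at only $O(N\LL^{-B'})$ points of $[1,N]$, for every $B'$. The trivial estimate of $U_{\kappa}$ finishes the proof. $\Box$

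\stm{Theorem 4.1.} \emph{For any $A>0$ there is $C_0>0$ such that, for any fixed $C\ge C_0$ and $R=\LL^C$,}
\[
\int_0^1|S(\alpha)-S_R(\alpha)|^2d\alpha\ll X^{2d-2}\LL^{-A}.
\]

\stm{Proof.} Choose $N\asymp X$ so that all $\psi_i\le N$ on $\BB$, and restrict $\Lambda,\Lambda',\Lambda''$ to $[1,N]$. We first replace $\Lambda$ by $\Lambda'$, one factor at a time. By Parseval's identity, the mean square of the $i$th difference is a sum of the type considered in Theorem 3.2, with $\ell_0$ the linear part of $\psi_i$.

The indicators of the sides of $\BB$ are included among the $b_j$. If a coordinate is proportional to $\ell_0$, its indicator is attached to $f$ instead. Thus $f$ is a translate of $(\Lambda-\Lambda')1_I$, where $I\subset[1,N]$ is an interval.

All these functions are $O(\LL)$, whatever $C$ is. So Theorem 3.2 provides an exponent $B$, independent of $C$, such that the mean square is at most $X^{2d-2}\LL^{-A}$ whenever $U_{\kappa}(f)\le\LL^{-B}$. By Lemmas 2.1, 4.3 and 4.4, this holds if $C$ is large enough.

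Next we replace $\Lambda'$ by $\Lambda_R$ in the same way. The exponent $B$ now depends on $C$. However, $f$ is a translate of $\Lambda''1_I$, so Lemmas 2.1 and 4.4 give $U_{\kappa}(f)\ll\LL^{-B}$ for every $B$. $\Box$

\sect{5}{The singular series and the singular integral.}

Put $I(\beta)=\int_{\BB}e(\beta Q(x))\,dx$.

\stm{Lemma 5.1.} \emph{The following bounds hold for any fixed integral form $Q$ of rank at least $m$. If $(a,q)=1$, $b\in\Z^d$ and $\epsilon>0$, then}
\[
\sum_{x\bmod q}e\Bigl(\frac{aQ(x)+b\cdot x}{q}\Bigr)\ll q^{d-m/2},\qquad I(\beta)\ll X^d(1+X^2|\beta|)^{-m/2+\epsilon}.
\]
\emph{If also $q\le X$, $|\beta|\le(qX)^{-1}$ and $\alpha=a/q+\beta$, then, uniformly in $\vartheta\in\mathbb R^d$,}
\[
\Bigl|\sum_{x\in\BB\cap\Z^d}e(\alpha Q(x)+\vartheta\cdot x)\Bigr|^2\ll X^{2d}\LL^m\,(q+qX^2|\beta|)^{-m}.
\]

\stm{Proof.} Let $M$ be the Hessian matrix of $Q$. By Weyl differencing, the squared modulus of the complete sum is at most $q^d$ times the number of solutions of $Mh\equiv0\pmod q$. This number is $O(q^{d-m})$. In the same way, choosing $m$ independent rows of $M$, we bound the last expression of the lemma by a constant times
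\[
X^{2d-2m}\Bigl(\sum_{|y|\ll X}\min\bigl(X,\|\alpha y\|^{-1}\bigr)\Bigr)^m .
\]
If $|\alpha-a_1/q_1|\le q_1^{-2}$ and $(a_1,q_1)=1$, the inner sum is $\ll X^2\LL(q_1^{-1}+X^{-1}+q_1X^{-2})$; see \cite[Ch.~2]{Vau}. For $X^2|\beta|\le1$ take $q_1=q$. Otherwise, Dirichlet's theorem with parameter $2/(q|\beta|)$ gives a fraction different from $a/q$, and its denominator satisfies $q_1\asymp1/(q|\beta|)$. The integral is treated likewise, with $\int_{|y|\ll X}\min(X,|\beta y|^{-1})\,dy$ in place of the inner sum. $\Box$

\vspace{0.3cm}

We return to a form of rank at least three. Then $I$ is integrable, and we put
\[
\Jint(y)=\int_{-\infty}^{\infty}I(\beta)e(-\beta y)\,d\beta,\qquad
\Jint_P(y)=\int_{|\beta|\le P/X^2}I(\beta)e(-\beta y)\,d\beta .
\]
By Fourier inversion, $\Jint$ is the continuous density of the image under $Q$ of Lebesgue measure on $\BB$. In particular, it is nonnegative and supported in $|y|\ll X^2$. For $P\ge1$, Lemma 5.1 gives
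\begin{equation}\label{J}
\Jint(y),\ \Jint_P(y)\ll X^{d-2},\qquad \Jint(y)-\Jint_P(y)\ll X^{d-2}P^{-1/3}.
\end{equation}

For $(a,q)=1$ put
\[
H(a/q)=\Av\Bigl(e(aQ/q)\prod_i\lambda_q(\psi_i)\Bigr),\qquad G(a/q)=H(a/q)\prod_{p\nmid q}\beta_p,
\]
\[
A(q,n)=\sideset{}{'}\sum_{a\bmod q}H(a/q)e(-an/q).
\]
By the Chinese remainder theorem, $A(q,n)$ is multiplicative in $q$. The moduli of the Fourier coefficients of $\lambda_q$ have sum at most $\tau(q)$, and at most $2$ if $q$ is a prime power. Hence Lemma 5.1 yields
\begin{equation}\label{G}
G(a/q)\ll q^{-3/2+\epsilon},\qquad A(p^k,n)\ll p^{-k/2}.
\end{equation}
The local density at $p$ is
\[
\gamma_p(n)=\lim_{k\to\infty}p^{-k(d-1)}\sum_{\substack{x\bmod p^k\\Q(x)\equiv n\ (\mathrm{mod}\ p^k)}}\prod_i\lambda_p(\psi_i(x))=\beta_p+\sum_{k\ge1}A(p^k,n).
\]
In rank three the product of these densities need not converge absolutely. We therefore work with the truncations
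\[
\Sing(n)=\prod_{p\le Z}\gamma_p(n),\quad Z=e^{\sqrt{\LL}},\qquad
\Sing_P(n)=\sum_{q\le P}\ \sideset{}{'}\sum_{a\bmod q}G(a/q)e(-an/q).
\]

\stm{Lemma 5.2.} \emph{Uniformly in $n$, we have $\gamma_p(n)=1+O(1/p)$ and $\Sing(n)\lesssim1$. If $1\le P\le Z$, then}
\[
\sum_{|n|\ll X^2}|\Sing(n)-\Sing_P(n)|^2\ll X^2P^{-1/2}.
\]

\stm{Proof.} For large $p$, the form $Q$ has rank at least three modulo $p$. So the congruence $Q(x)\equiv n\pmod p$ has $p^{d-1}+O(p^{d-2})$ solutions. The restriction of $Q$ to any affine hyperplane is nonconstant, so only $O(p^{d-2})$ of the solutions satisfy $p\mid\psi_i(x)$. Hence $\beta_p+A(p,n)=1+O(1/p)$, that is, $A(p,n)\ll1/p$. Together with (\ref{G}), this proves the first two assertions.

Multiplying out, we get
\[
\Sing(n)\prod_{p>Z}\beta_p=\sum_{q:\ p|q\,\Rightarrow\, p\le Z}\ \sideset{}{'}\sum_{a\bmod q}G(a/q)e(-an/q).
\]
The product on the left is $1+O(1/Z)$. Let $\eta=1/\ln Z$. The terms with $q>X$ contribute
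\[
\ll X^{-\eta}\prod_{p\le Z}\Bigl(1+\sum_{k\ge1}|A(p^k,n)|p^{k\eta}\Bigr)\le\frac1Z\prod_{p\le Z}\bigl(1+O(1/p)\bigr)\lesssim\frac1Z .
\]
By the large sieve \cite[Th.~7.7]{IK} and (\ref{G}), the squared moduli of the contributions of $P<q\le X$, summed over $n$, give
$\ll X^2\sum_{q>P}q^{-2+2\epsilon}\ll X^2P^{-1/2}$. $\Box$

\sect{6}{Application to the equation $\boldsymbol{Q(x)=n}$.}

We can now prove the main result.

\stm{Theorem 6.1.} \emph{Let $Q$ be an integral quadratic form in $d$ variables, of rank at least three. Let $\psi_1,\ldots,\psi_t$ be nonconstant integral affine forms with pairwise non-proportional linear parts, positive on a box $\BB\subset[-X,X]^d$. Then, for any fixed $A>0$,}
\[
\sum_n\Biggl|\sum_{\substack{x\in\BB\cap\Z^d\\Q(x)=n}}\ \prod_{i=1}^t\Lambda(\psi_i(x))-\Sing(n)\Jint(n)\Biggr|^2\ll\frac{X^{2d-2}}{(\ln X)^{A}},
\]
\emph{where $\Sing$ and $\Jint$ are defined in} \S\,5.

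\stm{Proof.} Take $C_0$ from Theorem 4.1 and put
\[
R=\LL^{C_0},\qquad P=R^{2t}\LL^{C_1},\qquad R_1=P^6,
\]
where $C_1\ge3A+3$ is a large constant. Let $\mathfrak M$ be the union of the disjoint arcs $|\alpha-a/q|\le PX^{-2}$ with $q\le P$ and $(a,q)=1$. Let $\mathfrak m$ be its complement in $\mathbb R/\Z$. Define $S^*(a/q+\beta)=G(a/q)I(\beta)$ on $\mathfrak M$, and $S^*=0$ on $\mathfrak m$.

\textsc{The minor arcs.} The moduli of the Fourier coefficients of $\Lambda_R$ have sum at most $R$. Given $\alpha\in\mathfrak m$, write $\alpha=a/q+\beta$ with $(a,q)=1$, $q\le X$ and $|\beta|\le(qX)^{-1}$. Then either $q>P$ or $X^2|\beta|>P$. By Lemma 5.1,
\[
\int_{\mathfrak m}|S_R|^2d\alpha\ll R^{2t}X^{2d-2}\LL^3\Bigl(\sum_{q>P}q^{-2}+P^{-2}\Bigr)\ll X^{2d-2}\LL^{-A}.
\]
By Theorem 4.1, the same bound holds with $S$ in place of $S_R$.

\textsc{The major arcs.} Here we use $S_{R_1}$. Let $q\le P$, $|\beta|\le PX^{-2}$ and $m_i\le R_1$. The function $e(aQ/q)\prod_ig_{m_i}(\psi_i)$ has period $\lesssim1$, while $e(\beta Q)$ has gradient $\lesssim X^{-1}$ on $\BB$. So the sum of their product over $\BB$ equals $I(\beta)$ times the mean of the first function, with an error $\lesssim X^{d-1}$. Summing over the $m_i$ and using Lemma 4.1, we get
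\[
S_{R_1}(a/q+\beta)=G(a/q)I(\beta)+O\bigl(X^dPR_1^{-1/2}\bigr).
\]
The set $\mathfrak M$ has measure $O(P^3X^{-2})$. Hence $\int_{\mathfrak M}|S_{R_1}-S^*|^2d\alpha\ll X^{2d-2}P^{-1}$. Using Theorem 4.1 once more, and adding the minor arcs, we arrive at
\begin{equation}\label{L2}
\int_0^1|S(\alpha)-S^*(\alpha)|^2d\alpha\ll X^{2d-2}\LL^{-A}.
\end{equation}

By Parseval's identity, the left side of (\ref{L2}) equals $\sum_n|r(n)-\Sing_P(n)\Jint_P(n)|^2$. Both $r(n)$ and $\Jint(n)$ vanish outside a range $|n|\ll X^2$. In that range we write
\[
\Sing\Jint-\Sing_P\Jint_P=\Sing\,(\Jint-\Jint_P)+(\Sing-\Sing_P)\,\Jint_P .
\]
By (\ref{J}) and Lemma 5.2, the squared moduli of this difference have sum $O(X^{2d-2}\LL^{-A})$, provided that $C_1$ is large enough. $\Box$

\sect{7}{Non-vanishing of the main term for almost all admissible $\boldsymbol{n}$.}

In the rest of the paper $t=d$ and $\psi_i(x)=x_i$, so that $\beta_p=1$ for all $p$.

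\stm{Theorem 7.1.} \emph{Let $Q$ be an integral quadratic form of rank at least three which takes a positive value at some point with positive coordinates. For any fixed $A>0$, the equation} (\ref{eq}) \emph{is solvable in primes for all but $O(N(\ln N)^{-A})$ admissible $n$ with $1\le n\le N$.}

\stm{Corollary.} \emph{All but $O(N(\ln N)^{-A})$ positive integers $n\le N$ with $n\equiv3$ or $11\pmod{12}$ have the form $p_1p_2+p_1p_3+p_2p_3$.}

\vspace{0.3cm}

The proof rests on a lower bound for the singular series.

\stm{Lemma 7.1.} \emph{For any fixed $A>0$, we have $\Sing(n)\gtrsim1$ for all but $O(X^2\LL^{-A})$ admissible $n$ with $1\le n\ll X^2$.}

\stm{Proof.} By Lemma 5.2, $\gamma_p(n)\ge1-c/p$ for some constant $c$. Hence the product over $2c<p\le Z$ is $\gtrsim1$.

Let $p\le2c$, and let $v_p$ be the $p$-adic valuation. Discarding $O(X^2\LL^{-A})$ values of $n$, we may suppose that $p^{v_p(2n)}\le\LL^A$ for all such $p$. Take a solution of $Q(x)=n$ in $p$-adic units. Since $x\cdot\nabla Q(x)=2n$, some partial derivative at $x$, say the first, has valuation $v\le v_p(2n)$.

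Change $x_2,\ldots,x_d$ by arbitrary multiples of $p^{2v+1}$. By Hensel's lemma, the equation can be restored by changing $x_1$ by a multiple of $p^{v+1}$. Thus $\gamma_p(n)\ge p^{-(d-1)(2v+1)}\gtrsim1$. $\Box$

\stm{Proof of Theorem 7.1.} It suffices to consider $N/2<n\le N$. Let $y_0>0$ be a value of $Q$ in $(0,1)^d$. Put $X=\sqrt{N/y_0}$ and $\BB=(0,X]^d$. Then $\Jint(n)=X^{d-2}j(n/X^2)$, where $j$ is the continuous density attached to the unit cube.

By homogeneity, every $y\in[y_0/2,y_0]$ is attained at an interior point of the cube, and $\nabla Q\ne0$ at that point. Taking $Q$ as a local coordinate there, we see that $j(y)>0$. So $\Jint(n)\gg X^{d-2}$ in our range.

Now apply Lemma 7.1, and then Theorem 6.1 with a sufficiently large exponent. We find that $r(n)\gtrsim X^{d-2}$ for all but $O(N\LL^{-A})$ admissible $n$ in the range. The points having a proper prime power as a coordinate contribute $\lesssim X^{d-1/2}$ to $\sum_nr(n)$. They can therefore account for this lower bound for only $\lesssim X^{3/2}$ values of $n$. $\Box$

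\stm{Proof of the Corollary.} We check that these $n$ are admissible. The point $(1,1,(n-1)/2)$ is a solution in $p$-adic units for $p=2$, and for every odd $p\nmid n-1$, including $p=3$. If $p\ge5$ divides $n-1$, take the point $(1,2,(n-2)/3)$. $\Box$

\stm{Remark.} Theorem 7.1 fails in rank two. For $x_1^2+x_2^2$, every $n=2p$ with $p\equiv1\pmod{60}$ is admissible. There are $\gg N/\ln N$ such $n\le N$, but only $O(N/\ln^2N)$ sums of two squares of primes.

\sect{8}{Equations in five primes and large prime factors.}

\stm{Theorem 8.1.} \emph{Let $Q(x)=Q_1(x_1,\ldots,x_{d_1})+Q_2(x_{d_1+1},\ldots,x_d)$, where the integral forms $Q_1$ and $Q_2$ have ranks at least three and two, respectively. Let $\BB=(0,X]^d$. Then, for any fixed $A>0$ and uniformly in $n$,}
\[
\sum_{\substack{x\in\BB\cap\Z^d\\Q(x)=n}}\Lambda(x_1)\cdots\Lambda(x_d)=\Jint(n)\prod_p\gamma_p(n)+O\Bigl(\frac{X^{d-2}}{(\ln X)^A}\Bigr),
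\]
\emph{and the product converges absolutely.}

\stm{Proof.} Put $d_2=d-d_1$, and mark the quantities attached to $Q_1$ and $Q_2$ by the indices $1$ and $2$. Then $S=S_1S_2$, $G=G_1G_2$ and $I=I_1I_2$. Lemma 3.1, applied to $Q_2(x)-Q_2(y)$, gives $\int_0^1|S_2|^2d\alpha\lesssim X^{2d_2-2}$. We use (\ref{L2}) for $S_1$ with a sufficiently large exponent. Cauchy's inequality yields
\[
r(n)=\int_{\mathfrak M}S_1^*(\alpha)S_2(\alpha)e(-\alpha n)\,d\alpha+O(X^{d-2}\LL^{-A}).
\]
On $\mathfrak M$, the Siegel--Walfisz theorem and partial summation give
\[
S_2(a/q+\beta)=G_2(a/q)I_2(\beta)+O(X^{d_2}\LL^{-B})
\]
for every $B$. Hence $r(n)=\Sing_P(n)\Jint_P(n)+O(X^{d-2}\LL^{-A})$, where $P\ge\LL^{3A}$.

The rank of $Q$ is at least five, so the proof of (\ref{G}) gives $G(a/q)\ll q^{-5/2+\epsilon}$. The series $\sum_qA(q,n)=\prod_p\gamma_p(n)$ therefore converges absolutely, and differs from $\Sing_P(n)$ by $O(P^{-1/3})$. It remains to use (\ref{J}). $\Box$

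\stm{Theorem 8.2.} \emph{Let $1<\theta<2$ be fixed. The number of triples of primes $X<p_1,p_2,p_3\le2X$ for which $p_1p_2+p_1p_3+p_2p_3$ has a prime factor exceeding $X^{\theta}$ is}
\[
\Bigl(\ln\frac2\theta+o(1)\Bigr)\frac{X^3}{(\ln X)^3}.
\]

\stm{Proof.} Take $Q=x_1x_2+x_1x_3+x_2x_3$ and $\BB=(X,2X]^3$. Then $\Jint(n)=Xj(n/X^2)$, where $j$ is continuous, is supported in $[3,12]$, and has integral $1$. Let $c(n)=1$ if $n$ has a prime factor exceeding $X^{\theta}$, and $c(n)=0$ otherwise. Fix $P\ge1$. By Theorem 6.1, Lemma 5.2 and Cauchy's inequality,
\[
\sum_nc(n)r(n)=\sum_nc(n)\Sing_P(n)\Jint(n)+O(X^3P^{-1/4})+o(X^3).
\]
For large $X$, an integer $n\le12X^2$ has at most one prime factor exceeding $X^{\theta}$. So, for $3X^2\le y\le12X^2$,
\[
\sum_{n\le y}c(n)e\Bigl(-\frac{an}q\Bigr)=\sum_{X^{\theta}<p\le y}\ \sum_{m\le y/p}e\Bigl(-\frac{apm}q\Bigr).
\]
If $2\le q\le P$ and $(a,q)=1$, the inner sum is $O(q)$, and the total is $o(X^2)$. If $q=1$, Mertens' formula gives $y\ln(2/\theta)+o(X^2)$. The term $q=1$ of $\Sing_P(n)$ equals $1$. Approximating $j$ uniformly by step functions, we obtain
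\[
\sum_nc(n)r(n)=X^3\Bigl(\ln\frac2\theta+O(P^{-1/4})+o(1)\Bigr).
\]
Let $X\to\infty$ and then $P\to\infty$. Each triple of primes is counted with weight $(1+o(1))\LL^3$, and the proper prime powers contribute $o(X^3)$. The theorem follows. $\Box$

\renewcommand{\refname}{\normalsize References}
\end{document}
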